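\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{Stable solutions to semilinear integro-differential equations:\\
universal estimates and the critical dimension}
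\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a symmetric translation invariant operator whose kernel is
measurable and comparable to $|z|^{-n-2s}$. We prove that stable solutions
of $Lu=f(u)$, with $f$ convex, satisfy a universal interior H\"older
estimate for $n\le4$ and every $0<s<1$. When $f$ is also nonnegative and
nondecreasing, the estimate holds up to the boundary of every smooth
domain. Dimension four is optimal. For every $n\ge5$ and every small $s$
we construct an operator with a smooth kernel whose extremal solution in
the ball is unbounded. For the fractional Laplacian of the same order,
interior regularity is known to hold through dimension seven.
\end{abstract}

\noindent\textit{2020 Mathematics Subject Classification.}
35B45, 35B65, 35R11, 47G20.
\par\noindent\textit{Keywords.} Integro-differential operators, stable
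solutions, rough kernels, critical dimension, extremal solutions.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns stable solutions of
\begin{equation}\label{equation}
 Lu=f(u),\qquad
 Lu(x)=\operatorname{p.v.}\int_{\R^n}\bigl(u(x)-u(x+z)\bigr)K(z)\dd z,
\end{equation}
where $f:\R\to\R$ is convex. For $0<s<1$ and $\Lambda\ge1$ we write
$L\in\mathfrak L(s,\Lambda)$ if $K$ is even and measurable and
\[
 \Lambda^{-1}|z|^{-n-2s}\le K(z)\le\Lambda|z|^{-n-2s}.
\]
This is the ellipticity class of Caffarelli and Silvestre \cite{CaSi}.
Let $f'$ be the left derivative of $f$. A solution is stable in an open
set $O$ if
\[
 \int_O f'(u)\xi^2\le\cE(\xi):=\frac12\iint
 \bigl(\xi(x)-\xi(y)\bigr)^2K(x-y)\dd x\dd y
 \qquad\text{for all }\xi\in C_c^\infty(O).
\]
We measure the size of a solution by
$\|u\|_{L^1_s}=\int_{\R^n}|u|(1+|x|^{n+2s})^{-1}\dd x$.

For the Laplacian, Brezis and V\'azquez \cite{BV} asked in which
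dimensions the extremal solution is bounded for all convex
nonlinearities. Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} showed
that the answer is $n\le9$, by means of a H\"older estimate independent
of $f\ge0$. See \cite{CabreICM} for a survey and \cite{HZZ} for
nonlinearities that change sign.

For the fractional Laplacian, Ros-Oton and Serra \cite{RS} obtained
bounded extremal solutions when $n<4s$, and when $n<10s$ for the
exponential. Cabr\'e and Sanz-Perela \cite{CS} proved a universal estimate
for $s=1/2$ and $n\le4$. Xiao \cite{Xiao} then found the optimal range for
nonnegative convex $f$. It consists of the pairs $(n,s)$ for which
$-2s\log|x|$ is not a stable solution, and it contains $n\le7$ for all $s$.

The proofs in \cite{CS,Xiao} use the extension problem and the invariance
of $(-\Delta)^s$ under dilations and rotations. None of these is available
for \eqref{equation}. For general smooth kernels and $s<1/2$, Cabr\'e,
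Cinti, and Serra \cite{CCS} control the total variation of a stable
solution by its supremum. To our knowledge, no universal bound for the
supremum itself was known in $\mathfrak L(s,\Lambda)$. We prove such a
bound, and we find the largest dimension in which it holds for all these
operators. Put
\[
 \alpha_n=\min\{1,2s\}\quad(n\le3),\qquad \alpha_4=\min\{s,1/2\}.
\]

\begin{theorem}[Interior estimate for general kernels]\label{interior}
Let $n\le4$, $0<s<1$, $L\in\mathfrak L(s,\Lambda)$, and let $f:\R\to\R$
be convex. Let $u\in L^\infty_{\rm loc}(B_2)\cap L^1_s$ be a stable
distributional solution of \eqref{equation} in $B_2$. Then, for every
$0<\alpha<\alpha_n$,
\[
 \|u\|_{C^\alpha(B_1)}\le C\|u\|_{L^1_s},\qquad C=C(n,s,\Lambda,\alpha).
\]
\end{theorem}

No sign condition is imposed on $f$. Below, $H^s_0(\Omega)$ denotes the
space of functions in $H^s(\R^n)$ that vanish outside $\Omega$.

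\begin{theorem}[Global estimate]\label{global}
Let $n\le4$, $0<s<1$, $L\in\mathfrak L(s,\Lambda)$, and let $\Omega$ be a
smooth bounded domain. Let $f$ be nonnegative, nondecreasing, and convex.
If $u\in H^s_0(\Omega)\cap L^\infty$ is a stable solution of
\eqref{equation} in $\Omega$, then, for every $0<\alpha<\min\{s,1/2\}$,
\[
 \|u\|_{C^\alpha(\R^n)}\le C\|u\|_{L^1(\Omega)},\qquad
 C=C(\Omega,s,\Lambda,\alpha).
\]
\end{theorem}

\begin{theorem}[Singular solutions from dimension five]\label{singular}
Let $n\ge5$ and $0<s<1/115$. There is $\Lambda$ with the following
properties.
\begin{enumerate}
\item There are $L_i\in\mathfrak L(s,\Lambda)$, positive nondecreasing
convex functions $f_i$, and bounded stable solutions $u_i\in H^s_0(B_1)$
of $L_iu_i=f_i(u_i)$ in $B_1$ such that $\|u_i\|_{L^1}$ stays bounded and
$\sup_{B_{1/2}}u_i\to\infty$.
\item There are $L\in\mathfrak L(s,\Lambda)$, a positive nondecreasing
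convex function $f$ with $\int^\infty1/f<\infty$, and an unbounded stable
solution $u\in H^s_0(B_1)$ of $Lu=f(u)$ in $B_1$.
\end{enumerate}
The kernels are smooth away from the origin, and
$|\nabla^kK(z)|\le C_k|z|^{-n-2s-k}$ for all $k$.
\end{theorem}

As a consequence, extremal solutions in smooth domains are bounded for all
orders, kernels, and convex nonlinearities exactly when $n\le4$
(Corollary~\ref{extremal}). In dimensions five, six, and seven, the
theorem of \cite{Xiao} is therefore a property of the fractional Laplacian
that does not follow from ellipticity.

\begin{remark}
These results identify the critical dimension for each fixed $s<1/115$,
and for all orders taken together. The number $1/115$ is not optimized.
For a fixed larger $s$ we prove only that the critical dimension is at
least four. It may be higher.
\end{remark}

The estimates start from the observation that, for convex $f$, the second
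differences of $u$ are subsolutions of the linearized equation. Stability
then bounds the nonlocal interaction between their positive and negative
parts. For first derivatives, this use of the interaction goes back to
\cite{CSV,CCS}. Its combination with convexity, and its use to control
positive parts in $H^{s-1}$, are taken from \cite{Xiao}. Functions of
second derivatives were used as test functions for the one-phase problem
by Jerison and Savin \cite{JS}. The new step is Lemma~\ref{fourier}, which
shows that these interactions control the $H^\sigma$ norm for
$1/2<\sigma<3/2$. It yields a Liouville theorem for $n\le4$, and the
estimates follow by blow-up, as in \cite{Serra}.

The singular solution comes from a kernel that has many widely separated
scales. Between two such scales $L$ acts as an operator of order zero, and
a nearly resonant slope of $f$ amplifies small perturbations. A part of the
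kernel concentrated near one long jump copies a peak of the solution to
another place. There it is amplified on a set narrower by a factor $t$.
Stability allows the height to grow by almost $t^{2-n/2}$, which is a gain
precisely when $n>4$.

\section{Preliminaries}

We write $v=v_+-v_-$ with $v_\pm=\max\{\pm v,0\}$,
$\langle x\rangle=(1+|x|^2)^{1/2}$, and
\[
 \Delta_hu=u-u(\cdot+h),\qquad \Delta_h^2u=2u-u(\cdot+h)-u(\cdot-h).
\]
Consider the changes $u\mapsto M^{-1}(u(x_0+r\,\cdot)-a)$, with $M,r>0$,
and rotations. They preserve $\mathfrak L(s,\Lambda)$, the convexity of the
nonlinearity, and stability.

Two linear results for $L\in\mathfrak L(s,\Lambda)$ are used, and only
qualitatively.
\begin{enumerate}
\item[(R1)] If $U\in L^\infty(\R^n)$ and $LU\in L^\infty(O)$ in
distributions, then $U\in C^\alpha_{\rm loc}(O)$ for every
$\alpha<\min\{1,2s\}$; see \cite[Section~2.4]{FR}. Also
$U\in H^s_{\rm loc}(O)$, as one sees by mollifying and testing with
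$\eta^2U$ for a cutoff $\eta$.
\item[(R2)] If $\Omega$ is smooth and bounded, $U\in H^s_0(\Omega)$, and
$LU\in L^\infty(\Omega)$, then $U\in C^s(\R^n)$; see \cite{RW}.
\end{enumerate}

Let $P_r=e^{r^2\Delta}$. For real $g\in L^2(\R^n)$ define
\[
 \cC(g)=\iint\frac{g_+(x)g_-(y)}{|x-y|^{n+2s}}\dd x\dd y,\qquad
 \|g\|_*^2=\int_0^1\|P_rg\|_2^2\,r^{1-2s}\dd r.
\]
By Plancherel's theorem, $\|\cdot\|_*$ is equivalent to the norm of
$H^{s-1}$. The form $\|g\|_*^2$ has a positive convolution kernel, which is
at least $c|z|^{2-n-2s}$ for $|z|\le1$. The next lemma is a Euclidean
version of \cite[Lemma~6.2]{Xiao}.

\begin{lemma}[Absolute values in $H^{s-1}$]\label{rectify}
For $g\in L^2(\R^n)$ and $0<\varrho\le1$,
\[
 \bigl\||g|\bigr\|_*^2\le\varrho^{2s-2}\|g\|_*^2+C\varrho^{2s}\cC(g).
\]
\end{lemma}
\begin{proof}
The function $r\mapsto\|P_r|g|\|_2$ is nonincreasing. Hence
$\||g|\|_*^2\le\varrho^{2s-2}\int_0^\varrho\|P_r|g|\|_2^2r^{1-2s}\dd r$.
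The kernel of $P_r^2$ is at most $Cr^{2s}|z|^{-n-2s}$, so
\[
 \|P_r|g|\|_2^2=\|P_rg\|_2^2+4\langle P_rg_+,P_rg_-\rangle
 \le\|P_rg\|_2^2+Cr^{2s}\cC(g).\qedhere
\]
\end{proof}

\section{Second differences and their sign interactions}

\subsection{The inequality given by stability}

\begin{lemma}\label{testing}
Let $f$ be convex. Let $u\in L^\infty(\R^n)$ satisfy $Lu=f(u)+\mathfrak h$
in $O$, with $|\mathfrak h|\le\varepsilon$, and the stability inequality
in $O$. Let $\eta\in C_c^\infty(O)$. Take $v=\Delta_hu$ if
$\supp\eta+h\subset O$, or $v=\Delta_h^2u$ if $\supp\eta\pm h\subset O$.
Then
\[
 \iint\eta(x)^2v_+(x)v_-(y)K(x-y)
 \le\frac12\iint(\eta(x)-\eta(y))^2v_+(x)v_+(y)K(x-y)
 +4\varepsilon\int\eta^2v_+ .
\]
\end{lemma}
\begin{proof}
Since $f(a)-f(b)\le f'(a)(a-b)$, we have $Lv\le f'(u)v+4\varepsilon$ near
$\supp\eta$. By (R1) we may test this with $\eta^2v_+$. The left side
becomes
\[
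 \cE(\eta v_+)-\frac12\iint(\eta(x)-\eta(y))^2v_+(x)v_+(y)K(x-y)
 +\iint\eta(x)^2v_+(x)v_-(y)K(x-y).
\]
Stability and density give $\int f'(u)(\eta v_+)^2\le\cE(\eta v_+)$.
\end{proof}

In a blow-up we pass this inequality to the limit. Let $O$ be $\R^n$ or
$\{x_n>0\}$, and let $0<\alpha<\min\{1,2s\}$. We call $u$ a \emph{limit
profile in $O$} if $u(0)=0$, $[u]_{C^\alpha(\R^n)}\le1$, and
\begin{equation}\label{sign}
 \iint\frac{\eta(x)^2v_+(x)v_-(y)}{|x-y|^{n+2s}}
 \le\Lambda^2\iint\frac{(\eta(x)-\eta(y))^2v_+(x)v_+(y)}{|x-y|^{n+2s}}
\end{equation}
for all $\eta$ and $v$ as in Lemma~\ref{testing}. In the half-space we also
require
\begin{equation}\label{half}
 u\ge0,\qquad u=0\ \text{ in }\{x_n\le0\},\qquad
 s-\tfrac12<\alpha<\min\{s,\tfrac12\}.
\end{equation}
If $u$ is a limit profile, so is $R^{-\alpha}u(R\,\cdot)$.

Suppose that $[u_k]_{C^\alpha(\R^n)}\le1$ and $u_k\to u$ locally uniformly.
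Suppose also that Lemma~\ref{testing} applies to $u_k$, with
$\varepsilon_k\to0$, in sets that eventually contain each compact subset of
$O$. Then $u$ satisfies \eqref{sign}. Indeed, the differences of $u_k$ are
bounded by $2|h|^\alpha$, so Fatou's lemma applies on the left and
dominated convergence on the right.

Fix $p$ with $n/2+\alpha<p<n/2+2s$, and put
$\omega(x)=\langle x\rangle^{-p}$.

\begin{lemma}[Weighted interaction estimate]\label{weighted}
Let $u$ be a limit profile in $O$ and let $0<|h|\le1$.
\begin{enumerate}
\item[(i)] One has $\cC(\omega v)\le C\|\omega v\|_*^2$ for
$v=\Delta_h^2u$ if $O=\R^n$. In the half-space the same holds for
$v=\Delta_h^2u$ with $h_n=0$, and for $v=\Delta_hu$ with $h_n\ge0$.
\item[(ii)] In the half-space, for $v=\Delta_h^2u$ and arbitrary $h$, there
is $g\in L^2$ with
\[
 \|g-\omega v\|_2^2\le C|h|^{1+2\alpha},\qquad
 \cC(g)\le C\|\omega v\|_*^2+C|h|^{1+2\alpha-2s}.
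\]
\end{enumerate}
\end{lemma}
\begin{proof}
The kernel
\[
 \frac{(\omega(x)-\omega(y))^2}{\omega(x)\omega(y)|x-y|^{n+2s}}
 +\frac{\one_{\{|x-y|>1\}}}{|x-y|^{n+2s}}
\]
is at most $C|x-y|^{2-n-2s}$ for $|x-y|\le1$. For $|x-y|>1$ it is at most a
constant times
\[
 \langle x-y\rangle^{-n-2s}+\langle x\rangle^{-p}\langle y\rangle^{p-n-2s}
 +\langle y\rangle^{-p}\langle x\rangle^{p-n-2s}.
\]
Each of these three kernels defines a bounded form on $H^{-1}$, because
$\langle x\rangle^{-p}$ and $\langle x\rangle^{p-n-2s}$ belong to $H^1$.
Thus the quadratic form of the first kernel is at most $C\|a\|_*^2$ for
$a\ge0$.

Let $O=\R^n$ and $g=\omega v$. Since $v$ is bounded and $\omega\in H^1$,
approximation allows $\eta=\omega$ in \eqref{sign}. The values $\omega(x)$
and $\omega(y)$ are comparable for $|x-y|\le1$. We obtain
$\cC(g)\le C\||g|\|_*^2<\infty$, and Lemma~\ref{rectify} with small
$\varrho$ proves (i).

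In the half-space, $v_+\le2u\le2(x_n)_+^\alpha$. Let $0\le\zeta\le1$ be a
smooth function of $x_n/\epsilon$ that vanishes for $x_n\le2\epsilon$ and
equals one for $x_n\ge3\epsilon$. Take $\epsilon=|h|$ in (ii) and any
$\epsilon\le1$ in (i). Use $\eta=\omega\zeta$, and put
$g=\omega(\zeta^2v_+-v_-)$. Then
$\|g-\omega v\|_2^2\le C\epsilon^{1+2\alpha}$. Integration in the
tangential variables and scaling give
\[
 \iint\frac{\omega(y)^2(\zeta(x)-\zeta(y))^2v_+(x)v_+(y)}{|x-y|^{n+2s}}
 \le C\int_0^\infty\!\!\int_0^\infty
 \frac{(\zeta(a)-\zeta(b))^2(ab)^\alpha}{|a-b|^{1+2s}}\dd a\dd b
 =C\epsilon^{1+2\alpha-2s}.
\]
The preceding argument now yields
$\cC(g)\le C\|\omega v\|_*^2+C\epsilon^{1+2\alpha-2s}$. This is (ii). For
(i), let $\epsilon\to0$ and use \eqref{half} and Fatou's lemma.
\end{proof}

\subsection{From interactions to Sobolev norms}

Let $\iota\in\{0,1\}$. Put $\Pi=\R^n$ if $\iota=0$. Put $\Pi=\{x_n=0\}$ if
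$\iota=1$, in which case we assume $n\ge2$. Denote by $\xi'$ the projection
of $\xi$ onto $\Pi$.

\begin{lemma}[Gain of regularity]\label{fourier}
Let $1/2<\sigma<3/2$ and $b>\sigma$. Let $U$ be real, with
$\|U\|_{H^{\iota\sigma/2}}\le1$. Suppose that for each $h\in\Pi$ with
$0<|h|\le1$ there is $g_h\in L^2$ such that
\begin{equation}\label{fourier-hyp}
 |h|^{2s-\iota}\cC(g_h)+\|\Delta_h^2U-g_h\|_2^2\le|h|^{2b}.
\end{equation}
Then $\int|\xi'|^{2\sigma}|\widehat U|^2\le C(n,s,\sigma,b)$.
\end{lemma}
\begin{proof}
Rotating the contour to the positive imaginary axis gives
\[
 \int_0^\infty\frac{(2-2\cos r)^2\cos2r}{r^{1+2\sigma}}\dd r
 =\operatorname{Re}\int_0^\infty\frac{(1-e^{\mathrm ir})^4}{r^{1+2\sigma}}\dd r
 =\cos(\pi\sigma)\int_0^\infty\frac{(1-e^{-y})^4}{y^{1+2\sigma}}\dd y<0.
\]
Put $\mathrm d\nu=|h|^{-\dim\Pi-2\sigma}\dd h$ on $\Pi$ and
$a_h(\xi)=(2-2\cos h\cdot\xi)^2$. By homogeneity and dominated
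convergence, there are $\kappa,c_0>0$ with
\[
 \int_\Pi a_h(\xi)\cos(2h\cdot\xi)e^{-\kappa|h|^2|\xi'|^2}\dd\nu
 =-2c_0|\xi'|^{2\sigma}.
\]
Let $m_h(\xi)=\cos(2h\cdot\xi)e^{-\kappa|h|^2|\xi'|^2-\iota|h|^4\xi_n^2}$.
The additional Gaussian factor changes the integral by at most
$C\iota|\xi_n|^\sigma$. The region $|h|>1$ contributes at most $C$. The
region $|h|<\kappa_1\epsilon$ contributes at most
$C|\xi'|^4(\kappa_1\epsilon)^{4-2\sigma}$. For a small fixed $\kappa_1$ and
all $\epsilon\le1$, it follows that
\begin{equation}\label{multiplier}
 \int_{\kappa_1\epsilon<|h|<1}a_hm_h\dd\nu
 \le-c_0|\xi'|^{2\sigma}+C\langle\xi\rangle^{\iota\sigma}
 \qquad(|\xi'|\le1/\epsilon).
\end{equation}

Choose an even Schwartz probability density on $\Pi$ whose Fourier
multiplier $\phi$ is nonnegative and supported in the unit ball. Let $T_h$
be the operator with multiplier $m_h(\xi)\phi(\epsilon\xi')$. For
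$\kappa_1\epsilon<|h|<1$ its kernel is even, nonnegative, and at most
$C|h|^{2s-\iota}|z|^{-n-2s}$. Write $W=\Delta_h^2U=g_h+e$. Then
\begin{align*}
 -\langle W,T_hW\rangle
 &\le2\langle(g_h)_+,T_h(g_h)_-\rangle+2\|T_hW\|_2\|e\|_2+\|e\|_2^2\\
 &\le C|h|^{2b}+2|h|^b\|T_hW\|_2 .
\end{align*}
The number $X=\int|\xi'|^{2\sigma}\phi(\epsilon\xi')|\widehat U|^2$ is
finite, and $\int\|T_hW\|_2^2\dd\nu\le CX$. Multiply \eqref{multiplier} by
$\phi(\epsilon\xi')|\widehat U|^2$ and integrate. Since $b>\sigma$, we get
$c_0X\le C+CX^{1/2}$. Now let $\epsilon\to0$.
\end{proof}

\section{Stability and interior regularity}

\begin{proposition}[Classification of limit profiles]\label{rigidity}
Let $n\le4$ and $0<\alpha<\alpha_n$. A limit profile in $\R^n$ vanishes
identically. A limit profile in the half-space is a nondecreasing function
of $x_n$.
\end{proposition}
\begin{proof}
Step~1. Put $U=\omega u$, so that $\|U\|_2\le C$. We have
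\[
 \omega\Delta_h^2u-\Delta_h^2U
 =\sum_\pm\Bigl(1-\frac{\omega}{\omega(\cdot\pm h)}\Bigr)U(\cdot\pm h).
\]
The coefficients equal $\pm h\cdot\nabla\log\omega+O(|h|^2)$ for $|h|\le1$.
Hence the $L^2$ norm of this sum is at most
$C|h|\|\Delta_hU\|_2+C|h|^2$. Suppose that
$\int\langle\xi'\rangle^{2\tau}|\widehat U|^2\le C$ for some $\tau\ge0$.
For $h\in\Pi$, Plancherel's theorem then gives
\begin{equation}\label{differences}
 \|\omega\Delta_h^2u-\Delta_h^2U\|_2\le C|h|^{\min\{2,\tau+1\}},\qquad
 \|\omega\Delta_h^2u\|_*\le C|h|^{\min\{2,\tau+1-s\}}.
\end{equation}
When Lemma~\ref{weighted}(i) applies, \eqref{fourier-hyp} therefore holds,
up to a constant factor, with
\begin{equation}\label{gain}
 g_h=\omega\Delta_h^2u,\qquad b=\min\{3/2,\ \tau+1-\iota/2\}.
\end{equation}

Let $O=\R^n$ and $\iota=0$. Apply Lemma~\ref{fourier} with $\tau=0$ and
then with $\tau=3/4$. We obtain $\|U\|_{H^\sigma}\le C$ for all
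$\sigma<3/2$.

In the half-space, first take $\iota=0$ and $\tau=0$. By
Lemma~\ref{weighted}(ii), \eqref{fourier-hyp} holds with $b=1/2+\alpha$.
Thus
\begin{equation}\label{normal}
 \|U\|_{H^\sigma}\le C\qquad(\sigma<1/2+\alpha).
\end{equation}
If $n\ge2$, take next $\iota=1$ and apply \eqref{gain} twice, starting from
some $\tau>1/2$. This bounds
$\int\langle\xi'\rangle^{2\sigma}|\widehat U|^2$ for
$\sigma<\min\{3/2,1+2\alpha\}$.

In both cases we have bounded
$\int\langle\xi'\rangle^{2\sigma}|\widehat U|^2$ for some
$\sigma>n/2-1+\alpha$, uniformly over all limit profiles.

Step~2. Fix $h\in\Pi$ and let $v=\Delta_h^2u$. Apply
Lemma~\ref{weighted}(i) and \eqref{differences} to
$R^{-\alpha}u(R\,\cdot)$ and $h/R$. The result is
\begin{equation}\label{decay}
 \iint\omega(x/R)\omega(y/R)\frac{v_+(x)v_-(y)}{|x-y|^{n+2s}}
 \le C_hR^{\,n-2s+2\alpha-2\min\{2,\sigma+1-s\}}.
\end{equation}
The exponent is negative, since $\sigma>n/2-1+\alpha$ and
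$\alpha<\alpha_n\le2+s-n/2$. Hence $v$ does not change sign. Each sequence
$k\mapsto u(x+kh)$, $k\in\mathbb Z$, is then convex or concave. It grows
sublinearly, so it is constant. This proves the first assertion, and it
shows that $u=u(x_n)$ in the half-space.

Step~3. In the half-space let $v=\Delta_hu$, where $h$ is a positive
multiple of $e_n$. By \eqref{half} and \eqref{normal}, $\|U\|_{H^s}\le C$.
Therefore $\|\omega\Delta_hu\|_*\le C|h|$ for $|h|\le1$. The same rescaling
bounds the left side of \eqref{decay} by
$C_hR^{n-2s+2\alpha-2}=o(R^{n-1})$. If the one-dimensional function $v$
changed sign, that side would be at least $cR^{n-1}$. So $v$ has one sign.
By \eqref{half}, $v\ge0$ forces $u=0$. Thus $v\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{interior}]
We claim that for each $\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{equation}\label{almost}
 [U]_{C^\alpha(B_{1/2})}\le\varepsilon[U]_{C^\alpha(\R^n)}
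 +C_\varepsilon\bigl(\|U\|_{L^\infty(\R^n)}+\|\mathfrak h\|_{L^\infty(B_1)}\bigr)
\end{equation}
whenever $U\in C^\alpha(\R^n)$ satisfies $LU=f(U)+\mathfrak h$ and the
stability inequality in $B_1$, with $f$ convex.

Otherwise there are counterexamples with $[U_k]_{C^\alpha(\R^n)}=1$ and
$\|U_k\|_\infty+\|\mathfrak h_k\|_\infty\to0$. Choose distinct
$x_k,y_k\in B_{1/2}$ with $|U_k(x_k)-U_k(y_k)|\ge\varepsilon r_k^\alpha$,
where $r_k=|x_k-y_k|$. Then $r_k\to0$. A subsequence of
$r_k^{-\alpha}(U_k(x_k+r_k\,\cdot)-U_k(x_k))$ converges locally uniformly
to a nonzero function. The rescaled errors are at most
$r_k^{2s-\alpha}\|\mathfrak h_k\|_\infty\to0$, so this function is a limit
profile in $\R^n$. This contradicts Proposition~\ref{rigidity}.

Take $\chi\in C_c^\infty(B_{3/2})$ equal to one on $B_{5/4}$. In $B_1$ we
have $L(\chi u)=f(u)+\mathfrak h$ with $|\mathfrak h|\le C\|u\|_{L^1_s}$.
The same localization and (R1) show that $u\in C^\alpha_{\rm loc}(B_2)$.
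Apply \eqref{almost} to $\chi u$, interpolate $L^\infty$ between $C^\alpha$
and $L^1$, and rescale. For $B_{2\rho}(x)\subset B_{7/4}$ this gives
\[
 \rho^{n+\alpha}[u]_{C^\alpha(B_{\rho/2}(x))}
 \le\varepsilon\rho^{n+\alpha}[u]_{C^\alpha(B_{3\rho/2}(x))}
 +C_\varepsilon\|u\|_{L^1_s}.
\]
Let $\Theta<\infty$ be the supremum of the left side over these balls.
Covering $B_{3\rho/2}(x)$ by balls of radius $\rho/8$ shows that
$\Theta\le C\varepsilon\Theta+C_\varepsilon\|u\|_{L^1_s}$. Choose
$\varepsilon$ small and interpolate once more.
\end{proof}

\section{Optimality of the dimension}

In this section $n\ge5$ and $0<s<1/115$. The constants $c,C,C_0,C_1,C_2$
depend only on $n,s$. We then choose a large integer $P$ and put
$\kappa=P^{-1/4}$. Finally we choose $t>0$ small. The symbols $O$, $o$, and
$\gg$ refer to $t\to0$ with $P$ fixed, and $O(t^\infty)$ means $O(t^k)$ for
all $k$.

The solution consists of nested generations of peaks. All quantitative
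estimates are uniform in the number of generations.

\subsection{The kernel of one generation}

Fix a radially nonincreasing $\varphi\in C_c^\infty(B_1)$ with
$\varphi=1-|x|^2$ in $B_{1/2}$, and write
$\varphi_r=r^{-n}\varphi(\cdot/r)$. Let $\nu\ge0$ be even and supported in
$B_{r/8}$, with integral $m$. Then $Y=\varphi_r*\nu$ satisfies
\begin{equation}\label{profile}
 \nabla^2Y=-\frac{2m}{r^{n+2}}I\ \text{ in }B_{3r/8},\qquad
 \frac{63}{64}\le\frac{r^nY(0)}m\le1,\qquad
 \frac{r^nY}m\le\frac{15}{16}\ \text{ outside }B_{3r/8}.
\end{equation}
Set $N=44$ and $\delta=t^{16}$. For $0\le j\le N$ put
\[
 r_j=t^{4+j},\qquad F_j=t^{8-j/4},\qquad H_j=F_j/\delta,\qquad m_j=H_jr_j^n.
\]
For $1\le j\le N$ put $R_j=20r_{j-1}$, $d_j=(C_0\kappa t^{-2}F_j)^{1/2}$,
and
\[
 \cP_j=\Bigl\{\pm d_j\Bigl(1+\frac i{4P}\Bigr)e_1:\ 1\le i\le P\Bigr\},
 \qquad \cP=\bigcup_j\cP_j .
\]
Let $B^p=B_{r_j/10}(p)$ for $p\in\cP_j$, and let
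$E=B_{2r_0}\cup\bigcup_{p\in\cP}B^p$. We call the balls $B^p$ satellites.
A central peak of width $r_{j-1}$ and height $H_{j-1}$ will produce peaks
of height about $\kappa H_j$ at the points of $\cP_j$. These in turn will
produce a central peak of width $r_j$ and height $H_j$.

The length $d_j$ is a constant multiple of $t^{3-j/8}$. This gives the
following separation properties.
\begin{enumerate}
\item[(G)] The points of $\cP\cup\{0\}$ are at distance $\gg r_0$ from each
other and from every nonzero sum $p+p'$ with $p,p'\in\cP$. Such a sum has
modulus at least $d_j/(4P)$ if $p\in\cP_j$. The sums with
$(p,p')\in\cP_j\times\cP_{j-1}$, $2\le j\le N$, are at mutual distance
$\gg r_0$ and have modulus at least $d_j/2$.
\end{enumerate}

We call weights $\theta=(\theta_p)_{p\in\cP}$ \emph{admissible} if
$0\le\theta_p=\theta_{-p}\le C_1\kappa\delta t^{-9/4}$. With
$\theta_*=\delta/(2P\kappa)=\kappa^3\delta/2$, define
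\[
 \cA=\sum_{j=1}^N\sum_{p\in\cP_j}
 \bigl(\theta_p\varphi_{R_j}+\theta_*\varphi_{r_j}\bigr)(\cdot-p),\qquad
 K_\theta=\cA+(1-\|\cA\|_1)\frac{\varphi}{\|\varphi\|_1}.
\]
We have $\|\cA\|_1=O(t^{55/4})$. Hence $K_\theta$ is an even probability
density supported in $B_{2d_N}$, and its second moment is at most $C$.

Let $\cR$ be a convolution operator with $0\le\widehat\cR\le1$, where hats
denote Fourier multipliers. Then
\begin{equation}\label{expansion}
 \sum_{i\ge1}(K_\theta*\cR)^{*i}=\sum_{i\ge1}(\cA*\cR)^{*i}+S,
 \qquad \|S\|_{C^2(\R^n)}\le C.
\end{equation}
Indeed,
\[
 \widehat S=\frac{(\widehat K_\theta-\widehat\cA)\widehat\cR}
 {(1-\widehat K_\theta\widehat\cR)(1-\widehat\cA\widehat\cR)},\qquad
 |\widehat S|\le\frac{C|\widehat\varphi|}{\min\{1,|\xi|^2\}}.
\]

\begin{lemma}[Stability of one generation]\label{one-stable}
For admissible $\theta$ and $\xi\in L^2(\R^n)$,
\[
 \langle\xi,\xi-K_\theta*\xi\rangle\ge(1-\delta/4)\int_E\xi^2.
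\]
\end{lemma}
\begin{proof}
Write $h=\xi\one_E=h_0+\sum_ph_p$ according to the components of $E$. By
(G), $\cA$ couples the central ball only to the satellites, and it couples
no two satellites. Also $\|h_p\|_1\|\varphi_{R_j}\|_2\le Ct^{n/2}\|h_p\|_2$
for $p\in\cP_j$. Therefore
\[
 |\langle h,\cA*h\rangle|
 \le C\sum_p(\theta_pt^{n/2}+\theta_*)\|h_p\|_2\|h_0\|_2
 \le\bigl(O(t^{(2n-9)/4})+C\kappa\bigr)\delta\|h\|_2^2 .
\]
Here $2n-9>0$ because $n\ge5$. Moreover, $\|\cA\|_1^2+|E|=o(\delta)$. By
\eqref{expansion} with $\widehat\cR=1$,
\[
 \langle h,(1-K_\theta*)^{-1}h\rangle\le(1+\delta/4)\|h\|_2^2.
\]
Apply the Cauchy--Schwarz inequality to $\|h\|_2^2=\langle\xi,h\rangle$.
\end{proof}

An even function $b\ge0$ in $C(\overline E)$, extended by zero, is
\emph{admissible} if
\begin{align}
 &b\le H_j\ \text{ in }B^p,\qquad
 \tfrac12\kappa m_j\le\int_{B^p}b\le2\kappa m_j
 &&(p\in\cP_j),\label{B1}\\
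 &b\le4H_{j-1}\ \text{ in }B_{2r_0}\setminus B_{2r_j}
 &&(1\le j\le N),\label{B2}\\
 &C_2^{-1}m_j\le\int_{B_{2r_j}}b\le C_2m_j&&(0\le j\le N).\label{B3}
\end{align}
For large $C_2$ and $P$, these functions form a nonempty closed convex set.

\subsection{The full operator and its resolvents}

The scale ratio $\ell$, the amplitude ratio $M$, and the related parameters
are
\begin{gather*}
 \ell=t^{57/(1-s)},\qquad \lambda=\ell^{-2s},\qquad M=\frac1{t\lambda},\qquad
 g=\frac\delta\lambda,\\
 \gamma=1+g-\delta,\qquad \Gamma=\frac{r_N}{8\ell},\qquad \tau=t^{1/2}r_N.
\end{gather*}
Since $0<s<1/115$, both $\lambda$ and $M$ tend to infinity as $t\to0$.
Direct substitution gives
\begin{equation}\label{relations}
 M=\frac{H_N\ell^2}{r_N^2},\qquad \frac Mg=t^2H_N,\qquad
 g^{-1/2}=8t\Gamma\gg d_N,\qquad \Gamma^2\le H_N=t^{-19}.
\end{equation}

Fix a number $k_0$ of generations and admissible data $(\theta^k,b^k)$ for
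$1\le k\le k_0$. Set $\theta^k=0$ and $b^k=0$ for $k>k_0$. In the variables
of generation $k$, the operator and the source are
\[
 \cL_kv=\sum_{i\ge0}\lambda^i\bigl(v-\ell^{-ni}K_{\theta^{k+i}}(\cdot/\ell^i)*v\bigr),
 \qquad
 w_k=\gamma\sum_{i\ge0}(\lambda M)^ib^{k+i}(\cdot/\ell^i).
\]
The kernel of $\cL_k$ is supported in $B_{2d_N}$ and has second moment at
most $C$. It is at most $t^{-C}|z|^{-n-2s}$ everywhere, and at least
$t^C|z|^{-n-2s}$ in $B_{1/2}$. Let $\cG_k\ge0$ be the kernel of
$(g+\cL_k)^{-1}$. Its mass is $1/g$.

\begin{lemma}[Locality]\label{locality}
One has $\cG_k\in L^1$, $\cG_k(x)\le t^{-C}|x|^{-n}$, and
$\int\cG_ke^{c\sqrt g|x|}\le C/g$. If $\rho\ge2d_N$, $z$ is continuous,
and $(g+\cL_k)z\le0$ in $B_\rho(x)\cap\{z>0\}$, then
\[
 z(x)\le Ce^{-c\rho\sqrt g}\sup_{B_{2\rho}(x)}z_+ .
\]
\end{lemma}
\begin{proof}
For small $c$, the bounds on the support and on the second moment show that
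$\Psi(y)=\sum_i\cosh(c\sqrt g\,y_i)$ satisfies $(g+\cL_k)\Psi\ge g\Psi/2$.
Comparison with $\Psi$ gives both exponential estimates.

Let $\psi$ be the symbol of $\cL_k$. Then
$g+\psi\ge t^C\langle\xi\rangle^{2s}$. Summing over the scales gives
$|\partial^\beta\psi|\le t^{-C}\langle\xi\rangle^{2s-|\beta|}$ for
$1\le|\beta|\le n$. Thus the derivatives of order $n$ of $(g+\psi)^{-1}$
have $L^1$ norm at most $t^{-C}$, which gives the pointwise bound. There is
no atom at the origin, since $(g+\psi)^{-1}\to0$ at infinity.
\end{proof}

When $k$ is fixed we omit it, and we write
\[
 K=K_{\theta^k},\qquad \cL=(1-K*)+L_>,\qquad w=\gamma b+w_> .
\]
Then $\supp w_>\subset B_\tau$, $\|w_>\|_1=o(\delta m_N)$, and
$\|w\|_1=O(t^{12})$. Let $\cG_>$ and $\cR$ be the kernels of
$(\delta+L_>)^{-1}$ and $(1+g+L_>)^{-1}$. They satisfy
\begin{equation}\label{resolvents}
 0\le\cR\le\cG_>,\qquad \cG=\cR+\cR*K*\cG,\qquad
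 \cG_>=\cR+\gamma\cR*\cG_>.
\end{equation}
The operator $\delta+L_>$ is a rescaling of $g+\cL_{k+1}$. So
Lemma~\ref{locality} applies to it, with decay length
$\ell g^{-1/2}=t^{1/2}\tau$. In particular,
\begin{equation}\label{tails}
 \int_{|x|>\tau}\cR=O(t^\infty),\qquad
 \sup_{|x|\ge4\tau}\cG_>*w_>=O(t^\infty),\qquad
 \sup_{|x|\ge\Gamma/8}\cG*w=O(t^\infty).
\end{equation}

\subsection{Passage to the next generation}

A \emph{state of generation $k$} is a pair of even functions
$v\in C(B_{2\Gamma})$ and $J\in C^2(B_\Gamma)$ such that
\begin{equation}\label{state}
 \begin{gathered}
 (g+\cL_k)v=J+w_k,\qquad -5gI\le\nabla^2J\le-\tfrac12gI
 \qquad\text{in }B_\Gamma,\\
 |v-\cG_k*w_k-J(0)/g|\le t^{-20}\qquad\text{in }B_{2\Gamma}.
 \end{gathered}
\end{equation}

\begin{proposition}\label{step}
Let $(v,J)$ be a state of generation $k\le k_0$. One can associate with it
a level $a=J(0)/g+O(1/g)$, admissible weights $\tilde\theta$, and a
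function $u$ on $B_{2\Gamma}$ with the following properties.
\begin{enumerate}
\item[(i)] The function $\tilde b=(u-a)_+\one_E$ is admissible, and
$\tilde b\le t^{-C}+\|w_>\|_\infty/\delta$. In $B_{\Gamma/8}\setminus E$
one has $u<a$.
\item[(ii)] There is $J'$ such that $(M^{-1}u(\ell\,\cdot),J')$ is a state
of generation $k+1$.
\item[(iii)] The number $a^+=MJ'(0)/g$ satisfies $cH_N\le a^+-a\le CH_N$.
Moreover, $u\le a^+-cH_N$ in $E\setminus B_{\ell\Gamma/8}$.
\item[(iv)] If $\tilde\theta=\theta$ and $\tilde b=b$, then $u=v$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the background.} Adding a constant to $v$, we may assume
$J(0)=0$. Let $\zeta$ be a radial cutoff at scale $\Gamma$, supported in
$B_\Gamma$ and equal to one in $B_{3\Gamma/4}$. Put $q=\cG*(\zeta J)$.
Lemma~\ref{locality} gives $q(0)=O(1/g)$ and
\[
 v=q+\cG*w+O(t^\infty)\qquad\text{in }B_{\Gamma/2}.
\]
It also shows that the even function $q_1=J+K*q$ satisfies
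$-6I\le\nabla^2q_1\le-\frac13I$ in $B_{\Gamma/4}$. Define $a$ by
$(1+g)a=q_1(0)-F_0/6$, and put $\psi=q_1-(1+g)a$. Since $F_0=r_0^2$,
\begin{equation}\label{background}
 r_0^2/6-3|x|^2\le\psi(x)\le(r_0^2-|x|^2)/6\qquad\text{in }B_{\Gamma/4}.
\end{equation}

\emph{Step 2: the copies.} Put
$\tilde w=(\cR\one_{B_\tau})*w=w^0+\sum_pw^p$, where $w^0$ comes from
$B_{2r_0}$ and $w^p$ from $B^p$. For $p'\in\cP_i$, the bounds
\eqref{B1}--\eqref{B3} give
\begin{equation}\label{copies}
 \begin{gathered}
 \varphi_{r_j}*w^0+\varphi_{r_j}*w^{p'}\le CH_j,\qquad
 \varphi_{R_j}*w^0\le CH_{j-1},\\
 \varphi_{R_j}*w^{p'}\le
 \begin{cases}
 t^{1/4}H_{j-1},&i<j-1,\\
 2\kappa H_{j-1},&i=j-1,\\
 t^{n-1/4}H_{j-1},&i\ge j.
 \end{cases}
 \end{gathered}
\end{equation}
Also, for $p\in\cP_j$,
\begin{equation}\label{sizes}
 \theta_pH_{j-1}\le Cd_j^2,\qquad \theta_*H_j=\kappa^3F_j/2=o(d_j^2).
\end{equation}
The bounds \eqref{copies} hold for the pieces of $w$ as well. Hence
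$\|\cA*w\|_\infty=O(t^{-5})$ and $\|\cA\|_1\|\cA*w\|_\infty=o(F_0)$. By
\eqref{resolvents}, $K*\cG$ is the left side of \eqref{expansion}. Using
\eqref{tails} and $\|w\|_1=o(F_0)$, we find in $B_{\Gamma/4}$ that
\begin{equation}\label{input}
 \cI_0:=J+K*v-(1+g)a=\psi+\cA*\tilde w+\mathfrak e,\qquad
 |\mathfrak e|=o(F_0),\quad |\nabla^2\mathfrak e|=o(r_N^{-2}).
\end{equation}
Put $Z_j=\varphi_{R_j}*w^0$. For weights $\tilde\theta$ to be chosen, set
\[
 \mathfrak c=\sum_j\sum_{p\in\cP_j}(\tilde\theta_p-\theta_p)Z_j(\cdot-p),
 \qquad \cI=\cI_0+\mathfrak c.
\]

Let $x\in B_{\Gamma/4}$ have distance at least $30r_0$ from
$\cP\cup\{0\}$. Then $\mathfrak c(x)=0$, and $\cA*\tilde w(x)$ consists of
copies of satellites centered at nonzero sums $p+p'$. By (G),
\eqref{copies}, and \eqref{sizes}, one of these copies may have size
$C\kappa|x|^2$, and all the others are $o(|x|^2)$. For large $P$,
\eqref{background} gives $\cI(x)\le-F_0$.

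\emph{Step 3: the satellites.} The constants $c,C$ in this step do not
depend on $C_0$ or $C_1$. Split the central part of $w$ at $|x|=2r_{j-1}$.
After smoothing, \eqref{profile} applies to the inner part with $r=R_j$.
The outer part is absent when $j=1$. Otherwise it contributes $o(H_{j-1})$
to $Z_j$ and to $R_j^2\nabla^2Z_j$, by \eqref{B2}. As $Z_j$ is even,
\begin{equation}\label{shape}
 Z_j(0)\ge cH_{j-1},\qquad
 \frac1{25}\min\Bigl\{1,\frac{|y|^2}{R_j^2}\Bigr\}
 \le1-\frac{Z_j(y)}{Z_j(0)}\le\frac{8|y|^2}{R_j^2}.
\end{equation}
For $p\in\cP_j$ and $|y|<30r_0$, property (G) gives
\[
 \cI(p+y)=\psi(p)+\tilde\theta_pZ_j(y)+O(d_j|y|)+\mathfrak e_p(y),\qquad
 |\mathfrak e_p|\le C\kappa^3F_j+o(F_0)\le\kappa F_j/2.
\]
Here $d_j^2/7\le-\psi(p)\le5d_j^2$ and $d_jr_j=o(F_j)$. Let
$\tilde\theta_p>0$ be the unique number for which
\begin{equation}\label{tuning}
 \int_{B^p}\cI_+=\delta\kappa m_j=\kappa F_jr_j^n.
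\end{equation}
By symmetry $\tilde\theta_p=\tilde\theta_{-p}$. Since $t^2d_j^2=O(F_j)$,
\eqref{shape} and \eqref{tuning} force
$\psi(p)+\tilde\theta_pZ_j(0)=O(F_j)$. Thus $\tilde\theta_pZ_j(0)$ is
comparable to $d_j^2$, and
$\tilde\theta_p\le CC_0\kappa\delta t^{-9/4}$. This determines $C_1$ in
terms of $C_0$ and $C_2$.

For $|y|\le1$ we may now write, with a constant $e_0$,
\[
 \frac{\cI(p+r_jy)}{\kappa F_j}=e_0-e_1(y)|y|^2+e_2(y),\qquad
 cC_0\le e_1\le CC_0,\qquad |e_2|\le1.
\]
The positive part has integral one over $B_{1/10}$. Integrating over the
ball of radius $C_0^{-1/(n+2)}$ shows that $e_0\le CC_0^{n/(n+2)}$. Fix
$C_0$ so large that this is much smaller than $cC_0$. For
$r_j/20\le|y|<30r_0$, the term $d_j|y|$ is
$o(d_j^2\min\{1,|y|^2/R_j^2\})$. Consequently
\begin{equation}\label{satellite}
 \cI\le C_0\kappa F_j\ \text{ in }B_{30r_0}(p),\qquad
 \cI\le-\kappa F_j\ \text{ in }B_{30r_0}(p)\setminus B_{r_j/20}(p).
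\end{equation}
In $B_{r_j}(p)$ we also have $|\nabla(\cI-\mathfrak e)|=O(F_j/r_j)$. So
$\cI$ oscillates there by $o(F_j)$ on balls of radius $\tau$.

\emph{Step 4: the center.} In $B_{30r_0}$ we have
$\cI=\psi+\sum_{j=1}^N(Y_j+Y_j')+\mathfrak e$, where
\[
 Y_j=\theta_*\varphi_{r_j}*\sum_{p\in\cP_j}w^p(\cdot+p),\qquad
 Y_j'=\varphi_{R_j}*\sum_{p\in\cP_j}\theta_pw^p(\cdot+p).
\]
The function $Y_j$ has the form \eqref{profile} with $r=r_j$ and
$m/r^n=\mu_jF_j$, where $2/5\le\mu_j\le2$. The function $Y'_j\ge0$ is
supported in $B_{21r_{j-1}}$, and
$Y_j'+r_{j-1}^2|\nabla^2Y_j'|=O(t^{5/2}F_{j-1})$. Recall that
$F_{j-1}=o(F_j)$. In $B_{30r_0}$ we therefore have
\begin{equation}\label{center}
 \begin{aligned}
 \cI&\le-F_0/6&&\text{for }|x|\ge3r_0/2,\\
 \cI&\le3F_{j-1}&&\text{for }|x|\ge3r_j/2,\quad 1\le j\le N,\\
 \cI&\ge F_j/10&&\text{for }|x|\le r_j/8,\quad 0\le j\le N,\\
 \cI&=Y_N+o(F_N)&&\text{everywhere},\\
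 \nabla^2\cI&=-(2\mu_NI+o(1))F_Nr_N^{-2}&&\text{for }|x|\le r_N/8.
 \end{aligned}
\end{equation}

\emph{Step 5: the new solution.} Define $u$ on $B_{2\Gamma}$ by
\begin{equation}\label{new}
 u=v-\cG*w+\cR*\bigl(K*\cG*w+w_>+\mathfrak c+\gamma(u-a)_+\one_E\bigr).
\end{equation}
The right side is a contraction in the supremum norm, with constant
$\gamma/(1+g)\le1-\delta/2$. Property (iv) follows from
\eqref{resolvents}. In $B_\Gamma$ we have
\begin{equation}\label{new-equation}
 (1+g+L_>)(u-a)=\cI+w_>+\gamma(u-a)_+\one_E.
\end{equation}
Put $y=\cG_>*w_>\ge0$ and $z=u-a-y$. By \eqref{resolvents},
\[
 z=v-\cG*w-a+\cR*(K*\cG*w+\mathfrak c)
 +\gamma\cR*\bigl((z+y)_+\one_E-y\bigr).
\]
The last bracket has modulus at most $|z|$ on $E$, and it is $O(t^\infty)$
outside $E$. Hence $|z|\le t^{-C}$ in $B_{2\Gamma}$.

Equation \eqref{new-equation} gives $(1+g+L_>)z\le\cI+\gamma z_+$ in
$B_\Gamma$ and $(\delta+L_>)z\ge\cI$ in $E$. Let $\Upsilon(r)=r/\delta$
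for $r\ge0$ and $\Upsilon(r)=r/(1+g)$ for $r\le0$. Comparing $z$ with
constants by Lemma~\ref{locality}, we get
\begin{equation}\label{two-sided}
 \begin{aligned}
 z(x)&\le\Upsilon\Bigl(\sup_{B_\tau(x)}\cI\Bigr)+O(t^\infty)
 &&\text{if }x\in B_{\Gamma/8},\\
 z(x)&\ge\delta^{-1}\inf_{B_\tau(x)}\cI-O(t^\infty)
 &&\text{if }B_\tau(x)\subset E.
 \end{aligned}
\end{equation}
Moreover, $\|y\|_1=o(m_N)$, and $y=O(t^\infty)$ outside $B_{4\tau}$.

On $B^p$ it follows that $\delta\tilde b=\cI_++o(F_j)$. So \eqref{tuning}
and \eqref{satellite} give \eqref{B1} for large $P$. The bounds
\eqref{center} give \eqref{B2} and \eqref{B3}, with a dimensional constant
$C_2$. The negative upper bounds for $\cI$ in Steps 2--4 give $u<a$ in
$B_{\Gamma/8}\setminus E$. This proves (i).

In $B_{r_N/8}=B_{\ell\Gamma}$ we have $u>a$, and so
$(\delta+L_>)u=\cI+\delta a+w_>$ there. Put
\[
 J'(x)=\frac{\cI(\ell x)+\delta a}{\lambda M},\qquad\text{so that}\qquad
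 a^+=a+\cI(0)/\delta.
\]
The equation in \eqref{state} then holds for the next generation. By
\eqref{relations} and \eqref{center}, $\nabla^2J'=-g(2\mu_NI+o(1))$. The
last condition in \eqref{state} follows from $|z|\le CH_N$ in $B_{r_N/4}$.
This proves (ii).

Finally, $\cI(0)$ is comparable to $F_N$. By \eqref{profile} and
\eqref{center}, $\cI\le\cI(0)-cF_N$ for $r_N/128\le|x|<30r_0$. For large
$P$, \eqref{satellite} gives the same bound near the satellites. Now (iii)
follows from \eqref{two-sided}.
\end{proof}

\subsection{The singular solution}

\begin{proof}[Proof of Theorem~\ref{singular}]
Step~1. Let $\Omega=B_{3\Gamma}$ and $T=C_3\Gamma^2$, where
$C_3=C_3(n,s)\ge32$ is chosen below. Put $J_1=g(T-|x|^2)$. For given
admissible data, solve
\[
 (g+\cL_1)v_1=J_1+w_1\ \text{ in }\Omega,\qquad v_1\in H^s_0(\Omega).
\]
The comparison principle, Lemma~\ref{locality}, and \eqref{tails} give
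\begin{equation}\label{initial}
 \begin{gathered}
 \max\{0,\cG_1*w_1-1\}\le v_1\le T-|x|^2+C/g+\cG_1*w_1\quad\text{in }\Omega,\\
 v_1\ge T/2\quad\text{in }B_\Gamma.
 \end{gathered}
\end{equation}
Thus $(v_1,J_1)$ is a state. Apply Proposition~\ref{step} successively. We
obtain states $(v_k,J_k)$, levels $a_k$, and new data
$(\tilde\theta^k,\tilde b^k)$ for $1\le k\le k_0$.

We apply Schauder's theorem to the map
$(\theta^k,b^k)_k\mapsto(\tilde\theta^k,\tilde b^k)_k$. The bound for
$\|\tilde b^k\|_\infty$ in Proposition~\ref{step}(i) involves only later
generations. By backward induction we can therefore add constraints
$\|b^k\|_\infty\le T_k$ that the map preserves.

The map is continuous for uniform convergence. Indeed, the resolvent
kernels depend continuously in $L^1$ on the weights, \eqref{tuning} is
strictly monotone at its solution, and \eqref{new} is a contraction.

The map is also compact. Let $\chi\in C_c^\infty(B_\Gamma)$ equal one on
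$E$. Since $2s<1$, \eqref{new-equation} shows that $(1+g+L_>)(\chi u)$ is
bounded. So $\chi u$ is the convolution of a bounded function with $\cR$,
and $\cR$ ranges over a compact subset of $L^1$. This gives
equicontinuity. Hence there is a fixed point.

Step~2. At the fixed point write $u=v_1$, $\bar a_k=M^{k-1}a_k$, and
$E_k=\ell^{k-1}E$. Proposition~\ref{step}(iv) gives
$v_k=M^{1-k}u(\ell^{k-1}\cdot)$ and $b^k=(v_k-a_k)_+\one_E$.

We claim that $u<\bar a_k$ outside $E_k$. Inside $\ell^{k-1}B_{\Gamma/8}$
this is Proposition~\ref{step}(i). Outside that ball, for $k=1$, it follows
from \eqref{initial}, since $a_1=T+O(1/g)$ and $\Gamma^2\gg1/g$. For the
inductive step, \eqref{relations} gives $Ma_{k+1}=a_k^++o(H_N)$, and the
claim follows from Proposition~\ref{step}(iii). The same relation shows
that
\begin{equation}\label{levels}
 cH_NM^{k-1}\le\bar a_{k+1}-\bar a_k\le CH_NM^{k-1}.
\end{equation}
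By the claim, $w_1=\gamma\sum_{k\le k_0}\lambda^{k-1}(u-\bar a_k)_+$.

It remains to remove the dependence of $J_1$ on $x$. Fix a smooth positive
radial probability density $\Phi$ that equals $\Phi(0)(1-|z|^2)$ in
$B_{1/2}$ and is a multiple of $|z|^{-n-2s}$ outside $B_1$. Define
$\varrho$ by $\varrho^{n+2}=\Phi(0)\int u$. By \eqref{initial}, $\varrho$
is comparable to $C_3^{1/(n+2)}\Gamma$. Choose $C_3$ so large that
$\varrho\ge12\Gamma$ and $\varrho^2\le T/2$. With
$\Phi_\varrho=\varrho^{-n}\Phi(\cdot/\varrho)$ we then have
$\Phi_\varrho*u=\beta-|x|^2$ in $\Omega$, where $0\le\beta\le T/2$. Set
\[
 L=g(1-\Phi_\varrho*)+\cL_1,\qquad
 f(r)=g(T-\beta)+\gamma\sum_{k\le k_0}\lambda^{k-1}(r-\bar a_k)_+ .
\]
Then $Lu=f(u)$ in $\Omega$, and $f$ is positive, nondecreasing, and convex.
From now on $t$ is fixed. The kernel of $L$ satisfies the ellipticity and
derivative bounds in the theorem, with constants independent of $k_0$.

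We have $f'(u)\le\gamma\sum_k\lambda^{k-1}\one_{E_k}$ and
$\gamma\le1-\delta/2$. Summing the rescaled inequalities of
Lemma~\ref{one-stable} gives
\begin{equation}\label{strict}
 \int_\Omega f'(u)\xi^2\le(1-\delta/4)\,\cE(\xi)
 \qquad(\xi\in H^s_0(\Omega)).
\end{equation}
By \eqref{initial}, $\|u\|_1$ is bounded independently of $k_0$. By
\eqref{B3} and \eqref{levels}, $\sup_Eu\ge\bar a_{k_0}\to\infty$. A
dilation proves the first assertion.

Step~3. Convexity gives $f(u)\le f(0)+f'(u)u$. Hence
$\cE(u)=\int f(u)u\le f(0)\int u+(1-\delta/4)\cE(u)$. So $\cE(u)$ and
$\int f(u)u$ are bounded independently of $k_0$.

Let $k_0\to\infty$ along a diagonal subsequence. We may assume that all
weights and levels converge, as do $\varrho$ and $\beta$, and that $u$
converges weakly in $H^s$, strongly in $L^2$, and almost everywhere. By
\eqref{levels}, the nonlinearities converge locally uniformly. The bound
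for $\int f(u)u$ makes $f(u)$ equi-integrable, so the equation passes to
the limit.

In the limit, $u\le\bar a_k$ outside $E_k$, and so \eqref{strict} persists.
The lower bound in \eqref{B3} persists as well, and so $u$ is unbounded.
Finally, \eqref{levels} shows that $f'$ grows at least like a positive
power. Thus $\int^\infty1/f<\infty$.
\end{proof}

\section{Global estimates and a Liouville theorem}

\begin{lemma}\label{half-line}
Let $L\in\mathfrak L(s,\Lambda)$ and $0<\alpha<s$. Let $u=u(x_n)$ be
nondecreasing, with $u=0$ for $x_n\le0$ and $[u]_{C^\alpha}<\infty$. If
$Lu=0$ in $\{x_n>0\}$, then $u=0$.
\end{lemma}
\begin{proof}
Integrating the kernel in the tangential variables reduces the problem to
$n=1$. Apply Kato's inequality to $(u*\rho-\varepsilon)_+$, where $\rho$ is
a sufficiently concentrated mollifier. In the limit, $Lu\le0$ in $\R$.

Suppose $u\ne0$. After mollification, $u$ is smooth with bounded
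derivatives, $Lu\le0$ in $\R$, and $Lu=0$ in $[1,\infty)$. In
$(-\infty,-1]$ we have $u=0$ and $Lu<0$. For large $b$, the function
$u_b=u(\cdot+b)$ satisfies $uLu_b=0$ and $\int u_bLu<0$.

Let $z=u_b-u\ge0$, and let $\eta$ be a cutoff at scale $R$ supported in
$[-R,R]$. Then
\[
 \int\eta u_bLu=\int\eta(zLu-uLz)=\int z\bigl(\eta Lu-L(\eta u)\bigr).
\]
The last bracket is $O(R^{\alpha-2s}+R^{-1}\log R)$ for $|x|\le2R$, and
$O(R^{1+\alpha}|x|^{-1-2s})$ otherwise. Also
$\int_{-\infty}^Xz\le CX^\alpha$ for $X\ge1$. The right side is therefore
$O(R^{2\alpha-2s}+R^{\alpha-1}\log R)$. It tends to zero, which is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
We may assume $\alpha>s-1/2$. The maximum principle gives $u\ge0$, and
(R2) gives $u\in C^\alpha(\R^n)$. If the estimate fails, there are
solutions with $[u_k]_{C^\alpha(\R^n)}=1$ and $\|u_k\|_1\to0$. Then
$\|u_k\|_\infty\to0$. Choose $x_k\in\Omega$ and $y_k\ne x_k$ with
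$|u_k(x_k)-u_k(y_k)|\ge r_k^\alpha/2$, where $r_k=|x_k-y_k|$. Then
$r_k\to0$.

If $\operatorname{dist}(x_k,\partial\Omega)/r_k$ is unbounded, rescaling at
$x_k$ produces a nonzero limit profile in $\R^n$. This contradicts
Proposition~\ref{rigidity}. Otherwise rescale at a nearest boundary point,
rotate, and keep the notation $u_k,f_k,L_k$. A subsequence converges to a
nonzero limit profile $u$ in the half-space. By
Proposition~\ref{rigidity}, $u$ is a nondecreasing function of $x_n$.

Let $\xi\in C_c^\infty(\{x_n>0\})$, $\varepsilon>0$, and $B=B_R(3Re_n)$
with $R$ large. For large $k$ we have $u_k-\varepsilon\le\inf_Bu_k$ on
$\supp\xi$. Test the equation with a cutoff in $B_{2R}(3Re_n)$. Since $f_k$
is nonnegative and nondecreasing, we obtain
\[
 f_k(u_k-\varepsilon)\le\frac1{|B|}\int_Bf_k(u_k)\le CR^{\alpha-2s}
 \qquad\text{on }\supp\xi.
\]
By convexity, $f_k(u_k)\le f_k(u_k-\varepsilon)+\varepsilon f_k'(u_k)$.
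Stability then gives
\[
 \limsup_{k\to\infty}\int f_k(u_k)\xi^2\le C_\xi(R^{\alpha-2s}+\varepsilon).
\]
Thus $f_k(u_k)\to0$ in $L^1_{\rm loc}(\{x_n>0\})$. Along a subsequence the
functions $|z|^{n+2s}K_k(z)$ converge weakly-$*$ in $L^\infty$. Hence
$Lu=0$ in the half-space for some $L\in\mathfrak L(s,\Lambda)$. This
contradicts Lemma~\ref{half-line}.
\end{proof}

Let $f$ be positive, nondecreasing, and convex, with $f(r)/r\to\infty$ as
$r\to\infty$. Consider
\begin{equation}\label{gelfand}
 Lu=\mu f(u)\ \text{ in }\Omega,\qquad u\in H^s_0(\Omega).
\end{equation}
Let $\mu^*$ be the supremum of the parameters for which a bounded solution
exists. For $0<\mu<\mu^*$, monotone iteration gives a minimal bounded
solution $u_\mu$. It increases with $\mu$, and the extremal solution is
$u^*=\lim_{\mu\uparrow\mu^*}u_\mu$.

\begin{corollary}[Extremal solutions]\label{extremal}
If $n\le4$, then $u^*$ is bounded for every $0<s<1$, every
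$L\in\mathfrak L(s,\Lambda)$, every smooth bounded domain, and every $f$ as
above. If $n\ge5$ and $0<s<1/115$, there are $L$ and $f$ for which the
extremal solution in $B_1$ is unbounded.
\end{corollary}
\begin{proof}
For $\mu<\mu'<\mu^*$, the function $z=u_{\mu'}-u_\mu$ is positive in
$\Omega$ and satisfies $Lz\ge\mu f'(u_\mu)z$. Testing with $\xi^2/z$ shows
that $u_\mu$ is stable. Let $\phi_1$ be the first Dirichlet eigenfunction
of $L$, which is positive in $\Omega$. Testing \eqref{gelfand} with
$\phi_1$ shows that $\mu^*<\infty$ and that $\int u_\mu\phi_1$ stays
bounded. For $n\le4$, Theorem~\ref{global} gives
\[
 \|u_\mu\|_\infty\le C\|u_\mu\|_1
 \le\tfrac12\|u_\mu\|_\infty+C'\int u_\mu\phi_1 .
\]
This proves the first assertion.

For the second, take $L,f,u$ from Theorem~\ref{singular}(2). We follow
\cite{BCMR,BV}. Put $h(r)=\int_0^r1/f$. For $0<\mu<1$, the function
$\Psi=h^{-1}(\mu h)$ is bounded and concave on $[0,\infty)$, and
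$L\Psi(u)\ge\Psi'(u)f(u)=\mu f(\Psi(u))$. Hence $\mu^*\ge1$.

If $u^*$ were bounded, \eqref{gelfand} with $\mu=1$ would have a bounded
minimal solution $u_1\le u$. For $z=u-u_1$, convexity and \eqref{strict}
would give
\[
 \cE(z)=\int\bigl(f(u)-f(u_1)\bigr)z\le\int f'(u)z^2\le(1-\delta/4)\,\cE(z).
\]
Then $u=u_1$ would be bounded, a contradiction.
\end{proof}

\begin{corollary}[A Liouville theorem]
Let $n\le4$, $L\in\mathfrak L(s,\Lambda)$, and let $f$ be convex. Every
stable solution of \eqref{equation} in $\R^n$ with
$|u(x)|\le C\langle x\rangle^\beta$ for some $0\le\beta<\alpha_n$ is
constant.
\end{corollary}
\begin{proof}
Choose $\beta<\alpha<\alpha_n$ and apply Theorem~\ref{interior} to
$u(R\,\cdot)$. It gives $[u]_{C^\alpha(B_R)}\le CR^{\beta-\alpha}$. Let
$R\to\infty$.
\end{proof}

\end{document}
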